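\documentclass[11pt, a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\hf}{h^{\mathrm{fold}}}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\dist}{dist}

\title[A nonhyperbolic measure of maximal entropy]{Folding entropy and a non-removable nonhyperbolic measure of maximal entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On every closed manifold of dimension at least three we find a $C^3$-open set of diffeomorphisms with a transitive partially hyperbolic set on which exactly one nonhyperbolic ergodic measure has the largest entropy. This measure is fully supported, exponentially mixing and Bernoulli, and it varies continuously with the diffeomorphism. The same holds near every non-degenerate isometric circle extension of a thin Smale--Williams solenoid, and there is a counterpart for open sets of $SL(2,\R)$-cocycles.

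The measure is not built by successive approximations. It solves a variational problem for Ruelle's folding entropy. We also compute the entropy spectrum of the center Lyapunov exponent between the two hyperbolic measures of maximal entropy. Each of its values is attained by a unique measure, and at zero it has a corner where the slope jumps by exactly one.
\end{abstract}
\maketitle

\section{Introduction}
An ergodic measure of a diffeomorphism is \emph{nonhyperbolic} if one of its Lyapunov exponents vanishes. Gorodetski, Ilyashenko, Kleptsyn, and Nalsky \cite{GIKN} discovered that such measures may be impossible to remove by a perturbation, see also \cite{KN}. Their measures are limits of carefully chosen periodic orbits. Kwietniak and \L\k{a}cka \cite{KL} showed that all aperiodic measures obtained in this way, which they call \emph{royal}, are loosely Kronecker. In particular, they have zero entropy.

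Later constructions produced larger measures. Flip-flop families give positive entropy \cite{BBD}, also together with full support \cite{BDK}. D\'{\i}az, Gelfert, and Rams described the entropy spectrum of the fibre exponent for step skew products and elliptic cocycles \cite{DGR1}, approximated its value at zero by entropies of nonhyperbolic ergodic measures \cite{DGR2}, and found loosely Bernoulli measures with zero exponent \cite{DGR3}. With Zhang they proved, for a broad class of partially hyperbolic diffeomorphisms, that every number \emph{below} the supremum of the entropies of nonhyperbolic ergodic measures is the entropy of one of them \cite{DGRZ}.

Each of these measures depends on infinitely many choices. It is natural to ask whether the diffeomorphism itself singles out a nonhyperbolic measure, in the way a transitive Anosov map singles out its Bowen--Margulis measure. In other words, is the supremum attained, and by how many measures? The usual tools do not apply. The set of nonhyperbolic ergodic measures is not closed. Moreover, for diffeomorphisms with center circles the measures of maximal entropy are typically hyperbolic, with center exponents of both signs \cite{RRTU}, and nonhyperbolic measures have definitely smaller entropy \cite{TY}. Hence no multiple of the logarithm of the center derivative has a nonhyperbolic equilibrium state. As far as we know, neither existence nor uniqueness of a maximiser was known for any open set of diffeomorphisms with center exponents of both signs.

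Here we prove both. On every closed manifold of dimension at least three there is a $C^3$-open set of diffeomorphisms $f$ with a locally maximal, transitive, partially hyperbolic set $\Lambda_f$ that carries \emph{exactly one nonhyperbolic ergodic measure of largest entropy} (Theorem~\ref{thm:manifold}). The set $\Lambda_f$ is homeomorphic to the product of a horseshoe and a circle, the kind of set on which zero exponents were first shown to persist. The measure has support $\Lambda_f$, mixes H\"older observables exponentially, is isomorphic to a Bernoulli shift, and depends continuously on $f$. The dimension cannot be lowered to get positive entropy, because of Ruelle's inequality. The same conclusions hold for all attractors close to a non-degenerate isometric circle extension of a thin solenoid (Theorem~\ref{thm:diffeo}). We also treat open sets of $SL(2,\R)$-cocycles (Corollary~\ref{cor:cocycle}).

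In fact, this measure belongs to a one-parameter family joining the two hyperbolic measures of maximal entropy. Every member of the family is the only ergodic measure that maximises entropy among those with its center exponent. The resulting spectrum has a strict local minimum at zero, and its one-sided derivatives there differ by exactly one (Theorem~\ref{thm:spectrum}).

The main idea is to remove this corner by changing the notion of entropy. We collapse the strong stable leaves and obtain an endomorphism of the two-torus. For it, we use Ruelle's folding entropy \cite{Ruelle} in place of the Kolmogorov--Sinai entropy. By an inequality of Liu \cite{Liu}, the two entropies agree on nonhyperbolic ergodic measures. The folding entropy has its own pressure function $P(s)$, associated with the $s$-th power of the center derivative. Counting preimages gives $P(0)$, measuring the length of center circles gives $P(-1)$, and these two numbers are equal. So if $P$ is differentiable, Rolle's theorem provides a parameter at which the equilibrium measure has zero center exponent.

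Differentiability and uniqueness come from a spectral gap. The center direction is not hyperbolic, so the gap has to come from the transversality of unstable directions with different pasts. This mechanism is due to Tsujii \cite{Tsujii1,Tsujii2}. Our Sobolev estimate is a version of those in \cite{AGT,Faure}, see also \cite{BE,CL,Zhang}, where the goal is to study physical measures. Our weights are only H\"older and our measures are in general singular, so we add an interpolation argument that turns the Sobolev estimate into a pointwise one. The variational step is the classical one for $g$-measures \cite{Ledrappier}. The proof of the Bernoulli property is inspired by \cite{DKR}.

Our results concern particular open sets. We need a contraction strong enough to make the strong stable foliation $C^2$. We do not obtain $C^1$-open sets, and we do not settle the question for general partially hyperbolic diffeomorphisms.

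\subsection*{Organisation of the paper}
Section~\ref{sec:basics} fixes the notation and introduces the torus maps we work with, together with two hypotheses, transversality and exactness. Section~\ref{sec:operators} contains the estimates for transfer operators, and Section~\ref{sec:gap} derives the spectral gap. Section~\ref{sec:spectrum} solves the variational problem. Section~\ref{sec:Bernoulli} proves the Bernoulli property. In Section~\ref{sec:open} we check the two hypotheses on open sets of maps. The main results (Theorems~\ref{thm:diffeo} and~\ref{thm:manifold}) appear in Section~\ref{sec:diffeo}, where we pass from endomorphisms to diffeomorphisms.

\section{Basic definitions and notation}\label{sec:basics}
We write $\T=\R/\Z$ and $x=(u,y)$ for points of $\T^2$. Measures are Borel probability measures, and $h(\nu)$ is the Kolmogorov--Sinai entropy. The letter $C$ stands for constants that may change from line to line.

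\subsection{Function spaces}
We denote by $C^\beta$ the space of $\beta$-H\"older functions. For a function on $\T^2$ or on $\R^2$ put
\[
[\phi]^2=\iint\frac{|\phi(x)-\phi(x')|^2}{\dist(x,x')^{5/2}}\,dx\,dx'.
\]
On $\R^2$ this is a constant multiple of $\int|\xi|^{1/2}|\hat\phi(\xi)|^2d\xi$. Let $\cH$ be the Sobolev space $H^{1/4}(\T^2)$, with the norm $\|\phi\|_{\cH}^2=\|\phi\|_2^2+[\phi]^2$. It embeds compactly in $L^2$ and contains $C^{1/2}$ as a dense subspace.

\begin{fact}\label{fact:sobolev}
\begin{enumerate}[(i)]
\item Let $(\omega_k)$ be a finite family of real functions in $C^{1/2}(\T^2)$. There is $B$, depending only on their number and norms, such that
\[
\sum_k[\omega_k\phi]^2\le2\Big\|\sum_k\omega_k^2\Big\|_\infty[\phi]^2+B\|\phi\|_2^2.
\]
If $\sum_k\omega_k^2=1$, then also $[\phi]^2\le2\sum_k[\omega_k\phi]^2+B\|\phi\|_2^2$.
\item If $\phi$ is supported in a disc of radius $1/10$, then the values of $[\phi]^2$ computed on $\T^2$ and on $\R^2$ differ by at most $C\|\phi\|_2^2$.
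\item If $k$ is a $2$-bi-Lipschitz homeomorphism of $\R^2$, then $[\phi\circ k]\le C[\phi]$ with an absolute constant $C$.
\item On $\T^2$ we have $\|\phi\|_\infty\le C\|\phi\|_2^{1/3}\|\phi\|_{C^{1/2}}^{2/3}$ and $\|\phi\|_{C^\gamma}\le C\|\phi\|_\infty^{1-2\gamma}\|\phi\|_{C^{1/2}}^{2\gamma}$ for $0<\gamma<1/2$.
\end{enumerate}
\end{fact}
\begin{proof}
For (i) use the identity
\[
\omega_k(x)\phi(x)-\omega_k(x')\phi(x')=\omega_k(x)(\phi(x)-\phi(x'))+(\omega_k(x)-\omega_k(x'))\phi(x')
\]
and the local integrability of $|x|^{-3/2}$. Items (ii) and (iii) follow from the definition of $[\phi]$. For the first part of (iv), note that $|\phi|\ge\|\phi\|_\infty/2$ on a disc of radius $(\|\phi\|_\infty/2\|\phi\|_{C^{1/2}})^2$. The second part is the usual interpolation between H\"older norms.
\end{proof}

\subsection{Folding entropy}
Let $F\colon\T^2\to\T^2$ be a local diffeomorphism and let $\nu$ be an invariant measure. Let $p_\nu(x')$ be the conditional probability of $x'$ in the finite set $F^{-1}(F(x'))$. The \emph{folding entropy} of $\nu$ is $\hf(\nu)=-\int\log p_\nu\,d\nu$. If $p\ge0$ has sum at most one on each set $F^{-1}(x)$, then Gibbs' inequality gives
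\begin{equation}\label{eq:gibbs}
\hf(\nu)\le-\int\log p\,d\nu,\quad\text{with equality if and only if } p=p_\nu\ \ \nu\text{-a.e.}
\end{equation}
Approximating $p_\nu$, we see that $\hf(\nu)$ is the infimum of the right-hand side over continuous positive $p$ whose sums equal one. Such a $p$ can be renormalised to fit any nearby map. Hence $\hf$ is upper semicontinuous in the pair $(F,\nu)$.

We always have $\hf(\nu)\le h(\nu)$, as one sees using a partition that separates preimages. In the other direction we use the following result.

\begin{thm}[Liu \cite{Liu}]\label{thm:Liu}
If $\nu$ is an ergodic measure of a $C^2$ local diffeomorphism of a closed manifold, then $h(\nu)\le\hf(\nu)+\sum|\lambda_i|$, where the sum runs over the negative Lyapunov exponents of $\nu$, counted with multiplicity.
\end{thm}

\subsection{Bernoulli processes}
A finite-valued stationary process is \emph{very weak Bernoulli} if for every $\eps>0$ there is $n$ with the following property. For a set of pasts of probability at least $1-\eps$, the conditional law of the next $n$ symbols can be coupled with the unconditional law so that the expected proportion of disagreements is below $\eps$. Such a process is isomorphic to a Bernoulli shift. A system generated by an increasing sequence of Bernoulli factors is Bernoulli. Both results can be found in \cite{Ornstein}.

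\subsection{Model maps (standing assumptions)}
Fix an integer $D\ge2$, a smooth function $\tau\colon\T\to\R$, and a smooth diffeomorphism $g$ of $\T$ with $D^{-1/2}<g'<D^{1/2}$. Put
\begin{equation}\label{eq:F0}
F_0(u,y)=(Du,\ g(y)+\tau(u)).
\end{equation}
A \emph{model map} is a $C^2$ map $F\colon\T^2\to\T^2$ in a small $C^2$-neighbourhood of $F_0$. It is a covering of degree $D$. We treat two variants at once.

In the \emph{solenoid variant} we set $A=A'=\T^2$, $N=D$, and $\eta\equiv1$.

In the \emph{horseshoe variant} we assume $D\ge4$ and set $I=[\frac1{2D},1-\frac1{2D}]$, $A=I\times\T$, and $I_j=(j+I)/D$. The set $F^{-1}(A)$ consists of $D$ annuli, close to $I_j\times\T$ for $0\le j<D$. Let $A'$ be the union of those with $1\le j\le D-2$, and let $N=D-2$. Fix a smooth function $\eta=\eta(u)$ with values in $[0,1]$ and support in $I$, equal to $1$ near $I_1\cup\dots\cup I_{D-2}$ and to $0$ near $I_0\cup I_{D-1}$.

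In both variants, an $n$-th preimage $x'$ of $x\in A$ is \emph{admissible} if $x',\dots,F^{n-1}(x')\in A'$. There are $N^n$ of them. We study invariant measures on the set
\[
K=\bigcap_{n\ge0}F^{-n}(A').
\]
The next fact collects standard consequences of the invariance of a horizontal cone field, the graph transform, and the H\"older section theorem \cite{HPS}. The bound $g'<D^{1/2}$ gives the exponent $1/2$.

\begin{fact}\label{fact:model}
A model map has an almost vertical invariant line field $E^c$ of class $C^{1/2}$, which depends continuously on $F$ in the uniform topology. Put
\[
a=\log\|DF|E^c\|,\qquad S_na=\sum_{k<n}a\circ F^k,\qquad b=e^{\|a\|_\infty},\qquad\chi(\nu)=\int a\,d\nu.
\]
\begin{enumerate}[(i)]
\item An ergodic measure $\nu$ has two Lyapunov exponents: a positive one and the \emph{center exponent} $\chi(\nu)$.
\item We have $\|DF^n(x)^{-1}\|\le C\max\{1,e^{-S_na(x)}\}\le Cb^n$, with $C$ locally uniform in $F$.
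\item The set $K$ is a disjoint union of $C^1$ \emph{center circles}, tangent to $E^c$ and of length between $1$ and $2$. Each is mapped diffeomorphically onto a center circle. Each is the image of exactly $N$ center circles, whose mutual distances are bounded below by a constant.
\item Admissible $n$-th preimages of points of $A$ are exponentially close to $K$, uniformly as $n\to\infty$.
\end{enumerate}
\end{fact}

\subsection{Transversality and exactness}
For a local diffeomorphism $G$ of $\T^2$ let
\[
T_n(G)=\sup_{x\in\T^2,\ |\xi|=1}\ \sum_{G^n(x')=x}|\det DG^n(x')|\,\big|DG^n(x')^{\mathsf T}\xi\big|^{-1/2}.
\]
The sequence $T_n(G)$ is submultiplicative. So $T(G)=\lim T_n(G)^{1/n}=\inf T_n(G)^{1/n}$ exists, is upper semicontinuous in the $C^1$ topology, and does not depend on the norm used for covectors. It is small when each covector is expanded along most inverse branches.

\begin{defn}
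A model map is \emph{transversal} if
\[
T(F)\,b^{14}<N^6D^{-4}.
\]
It is \emph{exact} if for every open set $U$ meeting $K$ there is $n$ such that every point of $A$ has an admissible $n$-th preimage in $U$.
\end{defn}
Transversality is an open condition. In the definition of exactness, if $n$ works, then so does every larger integer.

\section{Transfer operators}\label{sec:operators}
For a local diffeomorphism $G$ of $\T^2$ and a real function $W\in C^{1/2}$ we put
\[
L_{G,W}\phi(x)=\sum_{G(x')=x}W(x')\phi(x').
\]

\subsection{A Sobolev estimate}
\begin{lem}\label{lem:LY}
There is an absolute constant $C_0$ such that for every $C^2$ local diffeomorphism $G$ and every $W\in C^{1/2}$ there is $B$ with
\[
\|L_{G,W}\phi\|_{\cH}\le C_0\|W\|_\infty T_1(G)^{1/2}\|\phi\|_{\cH}+B\|\phi\|_2.
\]
The constant $B$ can be chosen uniformly for $G$ in a small $C^2$-neighbourhood and $W$ in a bounded subset of $C^{1/2}$.
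\end{lem}
\begin{proof}
Write $L=L_{G,W}$. This operator is bounded on $L^2$. Choose smooth functions $\rho_j$ with $\sum\rho_j^2=1$, supported in discs $\Delta_j$ of a small radius $\eps$ with centers $x_j$. Let $k_{ij}$ be the inverse branches of $G$ on $\Delta_j$, and let $A_{ij}=DG(k_{ij}(x_j))$. Let $\omega_{ij}$ equal $W\cdot(\rho_j\circ G)$ on $k_{ij}(\Delta_j)$ and zero elsewhere. Then
\[
\sum_{i,j}\omega_{ij}^2=W^2,\qquad\rho_jL\phi=\sum_i(\omega_{ij}\phi)\circ k_{ij}.
\]
We regard these functions as compactly supported functions on the plane. If $\eps$ is small, then $Dk_{ij}$ is as close to $A_{ij}^{-1}$ as we wish. Cutting off the nonlinear part, we extend $k_{ij}$ to a map of the form $\tilde k_{ij}\circ A_{ij}^{-1}$, where $\tilde k_{ij}$ is a $2$-bi-Lipschitz diffeomorphism of $\R^2$. The choice of $\eps$ is locally uniform in $G$.

Put $\phi_{ij}=(\omega_{ij}\phi)\circ\tilde k_{ij}$ and $d_{ij}=|\det A_{ij}|$. The Fourier transform of $\rho_jL\phi$ is $\sum_id_{ij}\hat\phi_{ij}(A_{ij}^{\mathsf T}\xi)$. By the Cauchy--Schwarz inequality,
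\[
|\xi|^{1/2}\Big|\sum_id_{ij}\hat\phi_{ij}(A_{ij}^{\mathsf T}\xi)\Big|^2
\le\Big(\sum_i\frac{d_{ij}|\xi|^{1/2}}{|A_{ij}^{\mathsf T}\xi|^{1/2}}\Big)\sum_id_{ij}|A_{ij}^{\mathsf T}\xi|^{1/2}\big|\hat\phi_{ij}(A_{ij}^{\mathsf T}\xi)\big|^2.
\]
The first factor is at most $T_1(G)$. Integrating in $\xi$ and using Fact~\ref{fact:sobolev}(iii), we obtain
\[
[\rho_jL\phi]^2\le T_1(G)\sum_i[\phi_{ij}]^2\le CT_1(G)\sum_i[\omega_{ij}\phi]^2
\]
with an absolute constant $C$. We sum over $j$ and apply Fact~\ref{fact:sobolev}(i)--(ii) to the families $(\rho_j)$ and $(\omega_{ij})$.
\end{proof}

\subsection{From the Sobolev estimate to pointwise estimates}
For a model map $F$ and $s\in\R$ let
\[
L_s=L_{F,\eta e^{sa}}.
\]
The function $L_s\phi$ depends only on the restriction of $\phi$ to $A$. For $x\in A$ we have
\begin{equation}\label{eq:admissible}
L_s^n\phi(x)=\sum_{x'}e^{sS_na(x')}\phi(x'),
\end{equation}
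where $x'$ runs over the admissible $n$-th preimages of $x$.

Let $|s|\le1$. We apply Lemma~\ref{lem:LY} to the iterates of $F$. Since $\cH$ embeds compactly in $L^2$, Hennion's theorem \cite{Hennion} shows that the essential spectral radius of $L_s$ on $\cH$ is at most $bT(F)^{1/2}$. On the other hand, $F^n$ has $D^n$ inverse branches, the weights are at most $b^n$, and the inverse branches of $F^k$ are $Cb^k$-Lipschitz. Hence
\begin{equation}\label{eq:holder}
\|L_s^n\phi\|_{C^{1/2}}\le Cn(Db^{3/2})^n\|\phi\|_{C^{1/2}}\quad\text{for }n\ge1.
\end{equation}
Transversality says precisely that
\begin{equation}\label{eq:margin}
\big(bT(F)^{1/2}\big)^{1/3}\big(Db^{3/2}\big)^{2/3}<N/b.
\end{equation}
Since this inequality is strict, it survives the small changes in these bounds needed to cover all $s$ in some open interval $J\supset[-1,0]$. We fix such a $J$.

\begin{prop}\label{prop:regular}
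Let $F$ be transversal and $s\in J$. There are $\gamma>0$ and $t_0<Nb^{-|s|}$ with the following properties.
\begin{enumerate}[(i)]
\item Outside the closed disc of radius $t_0$, the spectrum of $L_s$ on $\cH$ consists of finitely many eigenvalues of finite multiplicity. Their generalised eigenfunctions belong to $C^\gamma$.
\item The resolvent $(z-L_s)^{-1}$ is meromorphic for $|z|>t_0$ as a function with values in the bounded operators from $C^{1/2}$ to $C^\gamma$.
\item If $t>t_0$ is not the modulus of an eigenvalue and $\Pi_t$ is the spectral projection for $|z|>t$, then $\|L_s^n(1-\Pi_t)\phi\|_\infty\le Ct^n\|\phi\|_{C^{1/2}}$.
\end{enumerate}
\end{prop}
\begin{proof}
Write $L=L_s$. By \eqref{eq:margin} we can choose $\theta$ larger than the essential spectral radius, and $\Theta\ge\theta$ larger than the growth rate in \eqref{eq:holder}, so that $\theta^{1/3}\Theta^{2/3}<Nb^{-|s|}$. We may assume that no eigenvalue has modulus $\theta$. Let $q$ be a nonzero polynomial that annihilates $L$ on the finite-dimensional spectral subspace for $|z|>\theta$. For $\phi\in C^{1/2}$ we have
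\[
\|L^nq(L)\phi\|_2\le C\theta^n\|\phi\|_{C^{1/2}},\qquad\|L^nq(L)\phi\|_{C^{1/2}}\le C\Theta^n\|\phi\|_{C^{1/2}}.
\]
By Fact~\ref{fact:sobolev}(iv), for a small $\gamma$ there is $t_0\in[\theta,Nb^{-|s|})$ such that $\|L^nq(L)\phi\|_{C^\gamma}\le Ct_0^n\|\phi\|_{C^{1/2}}$. Now
\[
q(z)(z-L)^{-1}\phi=\frac{q(z)-q(L)}{z-L}\,\phi+\sum_{n\ge0}z^{-n-1}L^nq(L)\phi.
\]
The first term is a polynomial in $z$ and $L$ applied to $\phi$. The series converges in $C^\gamma$ for $|z|>t_0$. This proves (ii).

Taking residues, we see that the spectral projections map $C^{1/2}$ into $C^\gamma$. They have finite rank and $C^{1/2}$ is dense in $\cH$, so (i) follows. For (iii), integrate $z^n(z-L)^{-1}\phi$ over the circle $|z|=t$.
\end{proof}

\section{Exact transversal maps have a spectral gap}\label{sec:gap}
From now until the end of Section~\ref{sec:Bernoulli}, $F$ is an exact transversal model map.

\begin{thm}\label{thm:gap}
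For $s\in J$ the operator $L_s$ on $\cH$ has a simple eigenvalue $e^{P(s)}$, and the rest of its spectrum lies in a smaller disc. The function $P$ is real analytic. The eigenfunction $v_s$ is H\"older and positive on $A$. The Markov operator on $C(A)$ given by
\[
Q_s\phi(x)=\sum_{x'\in A',\,F(x')=x}p_s(x')\phi(x'),\qquad p_s=e^{sa-P(s)}\frac{v_s}{v_s\circ F},
\]
has a unique stationary measure $\mu_s$. This measure is $F$-invariant and its support is $K$. For every $\beta\in(0,1]$ there are $C$ and $\kappa<1$ such that
\begin{equation}\label{eq:decay}
\sup_A\Big|Q_s^n\phi-\int\phi\,d\mu_s\Big|\le C\kappa^n\|\phi\|_{C^\beta}.
\end{equation}
\end{thm}
\begin{proof}
We drop the index $s$. Let $r=\lim\|L^n1\|_\infty^{1/n}$. By \eqref{eq:admissible} we have $r\ge Nb^{-|s|}>t_0$. The series $R(z)=\sum z^{-n-1}L^n1$ converges uniformly for $|z|>r$ and for no smaller radius. By Proposition~\ref{prop:regular}(ii) it has a pole on the circle $|z|=r$. Since $|R(z)|\le R(|z|)$ for $|z|>r$, the point $r$ is a pole. The leading Laurent coefficient at $r$ is a nonzero function $v\ge0$ in $C^\gamma\cap\cH$ with $Lv=rv$.

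The function $v$ does not vanish identically on $K$. Otherwise, Fact~\ref{fact:model}(iv) would give $r^nv\le C\lambda^{-n}L^n1$ on $A$ for some $\lambda>1$. Then $v$ would vanish on $A$, and so would $Lv$ everywhere. By exactness and \eqref{eq:admissible}, $v>0$ on $A$. Thus $Q\phi=L(v\phi)/(rv)$ is a Markov operator on $C(A)$.

Let $w$ be an eigenfunction of $L$ with eigenvalue $r\lambda$, where $|\lambda|\ge1$. It is continuous and does not vanish identically on $A$. So $\psi=w/v$ is an eigenfunction of $Q$. As the powers of $Q$ are bounded, $|\lambda|=1$ and there are no nontrivial Jordan blocks. By Fact~\ref{fact:model}(iv), the maximum of $|\psi|$ is attained at some $x\in K$. Then $\psi(x')=\lambda^n\psi(x)$ for all admissible $n$-th preimages $x'$ of $x$. By exactness these preimages become arbitrarily dense in $K$. Hence $\psi$ is constant on $K$ and $\lambda=1$. By Fact~\ref{fact:model}(iv) again, $\psi$ is constant on $A$, so $w$ is a multiple of $v$. This gives the spectral gap with $e^{P(s)}=r$. The operator $L_s$ depends analytically on $s$, so $P$ is analytic.

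By Proposition~\ref{prop:regular}(iii), for $\phi\in C^{1/2}$ the functions $Q^n(\phi/v)$ converge uniformly on $A$ to a constant, with error at most $C\kappa^n\|\phi\|_{C^{1/2}}$. By mollification, a function of $C^\beta$-norm one is uniformly $\eps$-close on $A$ to some $\phi/v$ with $\|\phi\|_{C^{1/2}}\le\eps^{-C}$. Taking $\eps$ exponentially small in $n$, we get \eqref{eq:decay} with a larger $\kappa<1$. The limit defines a measure $\mu_s$, which is the only stationary one. It is carried by $K$ by Fact~\ref{fact:model}(iv), and it charges every open set meeting $K$ by exactness. It is invariant because $Q(\phi\circ F)=\phi$.
\end{proof}

More generally, $Q_s^n(\phi\cdot\psi\circ F^n)=\psi\,Q_s^n\phi$. Therefore $p_{\mu_s}=p_s$, and \eqref{eq:decay} shows that $\mu_s$ mixes H\"older observables exponentially. In particular, $\mu_s$ is ergodic.

\section{The entropy spectrum is attained, also at zero}\label{sec:spectrum}

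\subsection{A variational principle for the folding entropy}
\begin{lem}\label{lem:variational}
For $s\in J$ and every invariant measure $\nu$ on $K$ we have
\[
\hf(\nu)+s\chi(\nu)\le P(s),
\]
with equality if and only if $\nu=\mu_s$. The function $P$ is convex, $P'(s)=\chi(\mu_s)$, and
\[
P(-1)=P(0)=\log N.
\]
\end{lem}
\begin{proof}
We have $\int\log p_s\,d\nu=s\chi(\nu)-P(s)$, so the inequality is \eqref{eq:gibbs}. Equality means that $p_\nu=p_s$ almost everywhere. Then $\nu$ is stationary for $Q_s$ and equals $\mu_s$. Applying the inequality at $s'$ to $\mu_s$, we get $P(s')\ge P(s)+(s'-s)\chi(\mu_s)$. This gives convexity and the formula for $P'$.

Since $L_01=N$ on $A$, we have $P(0)=\log N$. For a center circle $\Gamma$ let $V(\Gamma)$ be the integral of $v_{-1}$ with respect to length on $\Gamma$. By the change of variables formula, $e^{nP(-1)}V(\Gamma)$ is the sum of $V$ over the $N^n$ center circles mapped onto $\Gamma$ by $F^n$. As $V$ is bounded above and below by positive constants, $P(-1)=\log N$.
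\end{proof}

\subsection{The entropy of the measures $\mu_s$}
By Theorem~\ref{thm:Liu} and Fact~\ref{fact:model}(i), every ergodic measure $\nu$ on $K$ satisfies
\begin{equation}\label{eq:sandwich}
\hf(\nu)\le h(\nu)\le\hf(\nu)+\max\{-\chi(\nu),0\}.
\end{equation}

\begin{lem}\label{lem:entropy}
For $\nu=\mu_s$ the second inequality in \eqref{eq:sandwich} is an equality.
\end{lem}
\begin{proof}
This is clear if $\chi(\mu_s)\ge0$. It remains to show that $h(\mu_s)\ge P(s)-(s+1)\chi(\mu_s)$.

Fix a center circle $\Gamma$, and let $\Gamma_w$ be the $N^n$ center circles mapped onto it by $F^n$. Let $\lambda_n$ be the probability measure on their union with density $Z_n^{-1}e^{(s+1)S_na}$ with respect to length. For a continuous $\phi$ and $0\le k\le n$, a change of variables gives
\[
Z_n=\int_\Gamma L_s^n1,\qquad\int\phi\circ F^k\,d\lambda_n=Z_n^{-1}\int_\Gamma L_s^{n-k}(\phi\,L_s^k1).
\]
By Theorem~\ref{thm:gap}, $\frac1n\log Z_n\to P(s)$, and the last integral tends to $\int\phi\,d\mu_s$ when $k$ and $n-k$ tend to infinity. Thus $\frac1n\sum_{k<n}F^k_*\lambda_n\to\mu_s$.

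Put $m_w=\lambda_n(\Gamma_w)$. The conditional density of $\lambda_n$ on $\Gamma_w$ is $e^{(s+1)S_na}/(Z_nm_w)$. Since $\Gamma_w$ has length at most $2$, Jensen's inequality shows that the conditional expectation of the logarithm of this density is at least $-\log2$. Averaging over $w$ yields
\[
-\sum_wm_w\log m_w\ge\log Z_n-(s+1)\int S_na\,d\lambda_n-\log2.
\]
Let $\cQ$ be a finite partition into small sets with $\mu_s$-null boundaries. By Fact~\ref{fact:model}(iii), each atom of $\bigvee_{k<n}F^{-k}\cQ$ meets at most one circle $\Gamma_w$. So the $\lambda_n$-entropy of this join is at least the left-hand side above. The usual argument from the proof of the variational principle \cite{Walters} bounds $h(\mu_s)$ below by the upper limit of these entropies divided by $n$. The lemma follows.
\end{proof}

\subsection{Measures maximising entropy}
By Lemma~\ref{lem:variational} and Rolle's theorem there is $s_*\in(-1,0)$ with $P'(s_*)=0$. We put $\mu_F=\mu_{s_*}$. Let $H(\alpha)$ be the supremum of the entropies of ergodic measures on $K$ with center exponent $\alpha$.

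\begin{thm}\label{thm:spectrum}
The measure $\mu_F$ is nonhyperbolic and
\[
h(\mu_F)=H(0)=\min_{-1\le s\le0}P(s).
\]
Every other nonhyperbolic ergodic measure on $K$ has smaller entropy. Furthermore, either all invariant measures on $K$ have zero center exponent, or the following statements hold.
\begin{enumerate}[(i)]
\item The function $P$ is strictly convex, and $P'(-1)<0<P'(0)$.
\item For $s\in[-1,0]$ and $\alpha=P'(s)$ we have
\[
H(\alpha)=P(s)-s\alpha+\max\{-\alpha,0\},
\]
and $\mu_s$ is the only ergodic measure with exponent $\alpha$ and this entropy.
\item The ergodic measures of maximal entropy on $K$ are $\mu_{-1}$ and $\mu_0$. Their entropy is $\log N>H(0)$.
\item The one-sided derivatives of $H$ at zero are $H'(0^-)=-s_*-1<0$ and $H'(0^+)=-s_*>0$.
\end{enumerate}
\end{thm}
\begin{proof}
Let $s\in[-1,0]$ and let $\nu$ be ergodic with $\chi(\nu)=\alpha=P'(s)$. By \eqref{eq:sandwich} and Lemma~\ref{lem:variational},
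\[
h(\nu)\le P(s)-s\alpha+\max\{-\alpha,0\},
\]
and equality forces $\nu=\mu_s$. By Lemma~\ref{lem:entropy}, equality holds for $\mu_s$. This proves (ii). Taking $s=s_*$ proves the first part of the theorem.

Suppose that $P$ is not strictly convex. Being analytic, it is affine, hence equal to $\log N$. Then $\mu_0$ gives equality in Lemma~\ref{lem:variational} for $s=-1$ as well. So $\mu_{-1}=\mu_0$, and $p_{-1}=p_0=1/N$ on $K$ by continuity. This says that $a=\log v_{-1}-\log v_{-1}\circ F$ on $K$, so all center exponents vanish.

Otherwise (i) holds. To get (iii), apply \eqref{eq:sandwich} and Lemma~\ref{lem:variational} with $s=0$ if $\chi(\nu)\ge0$ and with $s=-1$ if $\chi(\nu)\le0$. Finally, the function $\alpha=P'(s)\mapsto P(s)-s\alpha$ has derivative $-s$, which gives (iv).
\end{proof}

\begin{lem}\label{lem:continuity}
The measure $\mu_F$ and its entropy depend continuously on $F$ among exact transversal model maps.
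\end{lem}
\begin{proof}
Let $F_k\to F$, with operators $L_{s,k}$ and pressure functions $P_k$. The ratio $L_{s,k}v_s/v_s$ tends to $e^{P(s)}$ uniformly on $A$. By positivity, $P_k(s)\to P(s)$. Convexity gives $\min P_k\to\min P$, where the minima are over $[-1,0]$. Let $\nu$ be a limit point of $(\mu_{F_k})$. It is an $F$-invariant measure on $K$ with $\chi(\nu)=0$. By upper semicontinuity, $\hf(\nu)\ge\lim\min P_k=P(s_*)$. Lemma~\ref{lem:variational} gives $\nu=\mu_F$.
\end{proof}

\section{The maximising nonhyperbolic measure is Bernoulli}\label{sec:Bernoulli}
The vanishing of the center exponent is what makes the following proof work. It takes a time proportional to $\log(1/\eps)$ to bring two backward orbits $\eps$-close to each other, and a much longer time to separate them again.

\begin{thm}\label{thm:Bernoulli}
The natural extension of $(F,\mu_F)$ is isomorphic to a Bernoulli shift.
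\end{thm}
\begin{proof}
Read backwards, the natural extension is the stationary Markov chain on $K$ with transition operator $Q=Q_{s_*}$. Let $\cQ$ be a finite partition with $\mu_F$-null boundaries. It suffices to show that the $\cQ$-names of the chain form a very weak Bernoulli process. We do this by coupling the chain $(X_k)$ started at an arbitrary point of $K$ with the stationary chain $(Y_k)$.

Fix an integer $R$, let $\ell\to\infty$, and put $n=R\ell$. By \eqref{eq:decay} for Lipschitz functions and Kantorovich duality, the law of $X_\ell$ is within $C\kappa^\ell$ of $\mu_F$ in the Wasserstein distance. So we can couple the first $\ell$ steps in such a way that $\dist(X_\ell,Y_\ell)\le\kappa^{\ell/2}$ with probability $1-o(1)$. From then on, as long as the two points are close, we let them follow the same inverse branch with the largest possible probability.

Since $\chi(\mu_F)=0$, the ergodic theorem shows that, with probability $1-o(1)$,
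\[
\max_{k\le n}\Big|\sum_{i=1}^ka(Y_{\ell+i})\Big|=o(\ell).
\]
Assume this, and pull back the segment from $Y_\ell$ to $X_\ell$ along the branches chosen by $Y$. We claim that the first $n$ preimages have length at most $\kappa^{\ell/4}$. Suppose that this holds for the first $k-1$ of them. Then the $k$-th one has length $o(1)$, and $a$ oscillates by $o(1)$ on each of these $k$ arcs. So the Birkhoff sums $S_ka$ are $o(\ell)$ on the whole $k$-th arc. By Fact~\ref{fact:model}(ii), its length is at most $Ce^{o(\ell)}\kappa^{\ell/2}\le\kappa^{\ell/4}$. This proves the claim.

The function $p_{s_*}$ is $\gamma$-H\"older for some $\gamma>0$. Hence the probability that the chains choose different branches while they are $\kappa^{\ell/4}$-close is at most $C\kappa^{\gamma\ell/4}$ per step. Therefore, with probability $1-o(1)$, we have $\dist(X_k,Y_k)\le\kappa^{\ell/4}$ for all $\ell\le k\le\ell+n$. Each $Y_k$ has law $\mu_F$, which gives no mass to the boundary of $\cQ$. So the expected proportion of times $k\le\ell+n$ at which the names differ is at most $1/R+o(1)$, uniformly in the starting point.

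By the Markov property, the law of the future names given the past names is an average of such laws over starting points. As $R$ is arbitrary, the process is very weak Bernoulli.
\end{proof}

\section{Exactness and transversality hold on open sets}\label{sec:open}

\subsection{Maps of large degree}
Here the center dynamics may be far from isometric. An example to keep in mind is $\tau(u)=\cos2\pi u$ and $g(y)=y+\frac1{4\pi}\sin2\pi y$.

\begin{prop}\label{prop:large}
Assume that $g$ is not a rotation, that $\max\tau-\min\tau\ge1$, and that every level set of $\tau'$ has zero Lebesgue measure. If $D$ is large enough, then in both variants every map sufficiently $C^2$-close to $F_0$ is transversal and exact, and has an invariant measure on $K$ with positive center exponent.
\end{prop}
\begin{proof}
\emph{Transversality.} For $F_0$ the number $b$ does not depend on $D$. Let $\omega(\eps)$ be the supremum over $c\in\R$ of the measure of $\{|\tau'-c|\le2\eps\}$. By assumption, $\omega(\eps)\to0$ as $\eps\to0$. Consider preimages $(u'',y'')\mapsto(u',y')\mapsto x$ and a unit covector $\xi$. It is pulled back first to $\xi'$ and then to $\xi''$, where
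\[
\xi'=\big(D\xi_1+\tau'(u')\xi_2,\ g'(y')\xi_2\big),\qquad\xi''=\big(D\xi_1'+\tau'(u'')\xi_2',\ g'(y'')\xi_2'\big).
\]
Fix $\eps$ and let $D\to\infty$. If $|\xi_1'|\ge\eps/2$, then $|\xi''|\to\infty$ uniformly. This is the case for all $u'$ if $|\xi_2|\le1/2$. If $|\xi_2|>1/2$, it is the case unless $|\tau'(u')+D\xi_1/\xi_2|<\eps$. The points $u'$ are equally spaced, so the proportion of such exceptions is at most $\omega(\eps)$. For the exceptions we still have $|\xi''|\ge b^{-2}/2$. There are $D^2$ second preimages and the Jacobian is at most $D^2b^2$. Therefore
\[
T_2(F_0)\le D^4b^2\big(2b\,\omega(\eps)+o(1)\big).
\]
It follows that $T(F_0)=o(D^2)$. Since $N\ge D-2$, the map $F_0$ is transversal for large $D$, and so are its neighbours.

\emph{Exactness.} Put $I'=I$ in the horseshoe variant and $I'=[0,1]$ in the solenoid variant. A \emph{strip of width $w$} is a set $\{(u,y):u\in I',\ |y-\sigma(u)|\le w\}$, where $|\sigma'|\le2\|\tau'\|_\infty/D$. Choose $y_0$, $\delta>0$, and $\lambda>1$ with $g'>\lambda$ on $[y_0-3\delta,y_0+3\delta]$. Take $D$ large, and then $F$ close to $F_0$ in terms of $D$.

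The bound on $\sigma'$ is preserved by $F$. So for each $1\le j\le D-2$, the image of a strip of width $w\le\delta$ under the $j$-th branch contains a strip. Its width is at least $w/(2b)$, and at least $\lambda w$ if the first strip lies within $2\delta$ of the height $y_0$. Its central curve lies within $C/D$ of the height $g(\sigma(1/2))+\tau(j/D)$. As $j$ varies, these heights are $C/D$-dense in $\T$.

Let $U$ be an open set meeting $K$. Iterating a short horizontal segment through a point of $U\cap K$, we see that some image of $U$ along admissible branches contains a strip. At each further step we choose a branch that brings the central curve within $\delta$ of $y_0$. From the second step on, the width grows by the factor $\lambda$, until it reaches $\delta$. The $D-2$ images of this last strip have width at least $\delta/(2b)$ and $C/D$-dense heights. So they cover $A$, which proves exactness.

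Continuing the same choice of branches forever gives a forward orbit in $K$ that stays within $\delta$ of the height $y_0$. On the closure of this orbit $a>0$, which proves the last assertion.
\end{proof}

\subsection{Perturbations of isometric extensions}
We say that $\tau$ is \emph{non-degenerate} if it is not of the form $\psi(Du)-\psi(u)+\mathrm{const}$ with $\psi$ continuous. It is enough that $\tau$ has different averages on two periodic orbits of $u\mapsto Du$. So non-degenerate functions contain an open and dense set. The dichotomy used in the first step below goes back to Tsujii \cite{Tsujii2}, and the third step follows the scheme of Keller and Liverani \cite{KeLi}.

\begin{prop}\label{prop:isometric}
Let $D\ge2$ be arbitrary, let $g$ be the identity, and let $\tau$ be non-degenerate. In the solenoid variant, every map sufficiently $C^2$-close to $F_0$ is transversal and exact.
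\end{prop}
\begin{proof}
\emph{Step 1: transversality.} A \emph{past} of $u$ is a sequence $\mathbf u=(u_j)_{j\ge0}$ with $u_0=u$ and $Du_{j+1}=u_j$. Its \emph{slope} is
\[
c(\mathbf u)=\sum_{j\ge1}D^{-j}\tau'(u_j).
\]
We claim that every $u$ has two pasts with different slopes. Otherwise, all pasts of some point have the same slope. The same is then true for its iterated preimages, which are dense, and by continuity for all points. The common slope $c(u)$ is continuous and satisfies $Dc(Du)=c(u)+\tau'(u)$. Integrating, we get $\int c=0$. So $c=\psi'$ for a function $\psi$ on $\T$, and $\tau(u)-\psi(Du)+\psi(u)$ is constant. This contradiction proves the claim.

Let $c_n$ denote the $n$-th partial sum of the series for $c$. By compactness there are $m$ and $\delta>0$ such that every $u$ has two pasts of length $m$ with this property: for $n\ge m$, the values of $c_n$ on any of their continuations differ by at least $\delta$.

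The transpose of $DF_0^n$ sends $\xi$ to $(D^n(\xi_1+c_n\xi_2),\xi_2)$, and the Jacobian is $D^n$. We compute $T_n$ with the norm $\max\{|\xi_1|/c_*,|\xi_2|\}$, where $c_*=1+2\|\tau'\|_\infty$. Then $T_n/D^{2n}$ is a supremum of averages over the pasts of length $n$. Let $\xi$ have norm one. If $|\xi_2|<1$, then $|\xi_1+c_n\xi_2|\ge1$ and all terms are $o(1)$ as $n\to\infty$. If $|\xi_2|=1$, then all terms are at most one, and the continuations of one of our two pasts give terms that are $o(1)$. Hence
\[
T_n/D^{2n}\le1-D^{-m}+o(1),
\]
and $T(F_0)<D^2$. Since $b=1$ and $N=D$, the map $F_0$ is transversal, and so are its neighbours.

\emph{Step 2: decay for $F_0$.} Let $\cP_F=L_{F,1/|\det DF|}$. This operator preserves the Lebesgue integral, and hence the subspace $\cH_0\subset\cH$ of functions with zero integral. The operator $\cP_{F_0}=L_0/D$ is the $L^2$-adjoint of the isometry $\phi\mapsto\phi\circ F_0$. Suppose that it has an eigenfunction $\phi\in\cH_0$ with an eigenvalue $\lambda$ of modulus one. Then $\phi=\lambda\,\phi\circ F_0$, and $\phi$ is continuous by Proposition~\ref{prop:regular}. Its Fourier coefficients in $y$ satisfy
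\[
\phi_k(u)=\lambda e^{2\pi ik\tau(u)}\phi_k(Du).
\]
So each $|\phi_k|$ is constant. Also $\phi_0=0$, because $u\mapsto Du$ is mixing. If $\phi_k\ne0$ for some $k\neq0$, then for nearby points $u,u'$ with corresponding pasts,
\[
\frac{\phi_k(u')}{\phi_k(u)}=\exp\Big(-2\pi ik\sum_{j\ge1}\big(\tau(u_j')-\tau(u_j)\big)\Big).
\]
Differentiating at $u'=u$ shows that the slope does not depend on the past, contrary to Step~1. As the essential spectral radius is less than one, $\cP_{F_0}$ has spectral radius less than one on $\cH_0$.

\emph{Step 3: exactness near $F_0$.} By Step~1 and Lemma~\ref{lem:LY} there are $m$ and $B$ such that
\[
\|\cP_F^m\phi\|_{\cH}\le\tfrac14\|\phi\|_{\cH}+B\|\phi\|_2
\]
for all $F$ near $F_0$. For each fixed $j$, the operators $\cP_F^j$ converge to $\cP_{F_0}^j$ strongly on $L^2$ as $F\to F_0$. The convergence is therefore uniform on the unit ball of $\cH$. Iterating the displayed inequality and using Step~2, we find $k$ such that $\cP_F^{km}$ has norm at most $1/2$ on $\cH_0$ for all $F$ near $F_0$. Thus $\|\cP_F^n\phi\|_2$ decays exponentially for $\phi\in\cH_0$, with constants independent of $F$.

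As in \eqref{eq:holder}, for any $\eps>0$ we have $\|\cP_F^n\phi\|_{C^{1/2}}\le C_\eps e^{\eps n}\|\phi\|_{C^{1/2}}$ once $F$ is close enough to $F_0$. By Fact~\ref{fact:sobolev}(iv), there are $C$ and $\kappa<1$, independent of $F$ near $F_0$, such that
\[
\|\cP_F^n\phi\|_\infty\le C\kappa^n\|\phi\|_{C^{1/2}}\quad\text{whenever}\quad\int\phi=0.
\]
The function $\cP_F1-1$ tends to zero in $C^{1/2}$ as $F\to F_0$. Summing a telescoping series, we get $\cP_F^n1\ge1/2$ for all $n$ if $F$ is close to $F_0$. Let $\psi\ge0$ be smooth, with integral one and support in a given open set $U$. Since $\cP_F^n(\psi-1)\to0$ uniformly, $\cP_F^n\psi>0$ everywhere for large $n$. This means that $F^n(U)=\T^2$.
\end{proof}

\section{Diffeomorphisms with a unique nonhyperbolic measure of maximal entropy}\label{sec:diffeo}

\subsection{Lifting model maps}
Let $B$ be the closed unit ball of $\R^{d-2}$. For a smooth $\zeta\colon\T\to\frac12B$ and a small $\rho>0$ define a local diffeomorphism of $\T^2\times B$ into its interior by
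\begin{equation}\label{eq:lift}
f_0(u,y,z)=\big(F_0(u,y),\ \rho z+\zeta(u)\big).
\end{equation}
In the solenoid variant we take $d\ge4$ and $\zeta(u)=\frac12(\cos2\pi u,\sin2\pi u,0,\dots,0)$. We let $V$ be the interior of $\T^2\times B$.

In the horseshoe variant we take $d\ge3$. We choose $\zeta$ constant near each of $I_1,\dots,I_{D-2}$, with distinct values. We let $V$ be the interior of $\bigcup_{j=1}^{D-2}I_j^+\times\T\times B$, where $I_j^+$ is a slightly enlarged $I_j$.

In both variants, if $\rho$ is small, then $f_0$ is an embedding on a neighbourhood of $\overline V$. For an embedding $f$ that is $C^3$-close to $f_0$ there, let $\Lambda_f$ be the set of points whose full orbit stays in $V$. It is compact, and it is an attractor in the solenoid variant.

\begin{lem}\label{lem:quotient}
If $\rho$ is small and $f$ is $C^3$-close to $f_0$, then there are a $C^2$ submersion $\pi\colon\T^2\times B\to\T^2$ and a model map $F$ with $\pi\circ f=F\circ\pi$ on $V$. Both depend continuously on $f$ in the $C^2$ topology, and $F=F_0$ for $f=f_0$. The map $\pi$ identifies $(\Lambda_f,f)$ with the natural extension of $(K,F)$. The Lyapunov exponents of an ergodic measure on $\Lambda_f$ are those of its projection, together with $d-2$ negative ones.
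\end{lem}
\begin{proof}
In the horseshoe variant, we first extend $f|\overline V$ by a cut-off to a map of $\T^2\times B$ that is $C^3$-close to $f_0$. Injectivity outside $V$ is not needed.

Consider the graph transform that pulls back plane fields close to the $z$-direction. It contracts fibres at a rate close to $\rho\sup\|DF_0^{-1}\|$. For small $\rho$ this rate is less than $(\sup\|Df\|)^{-2}$. By the $C^r$ section theorem \cite{HPS}, the invariant field $E^{ss}$ is $C^2$ and depends continuously on $f$ in the $C^2$ topology. It is tangent to the strong stable foliation, whose leaves are graphs over $B$. Let $\pi$ be the projection along the leaves to $\T^2\times\{0\}$, and let $F(x)=\pi(f(x,0))$.

The map $f$ contracts leaves into leaves. So each backward $F$-orbit in $K$ determines a nested sequence of images of leaves, which shrinks to exactly one point of $\Lambda_f$. Every point of $\Lambda_f$ arises in this way. Finally, $D\pi$ conjugates the action of $Df$ on the quotient by $E^{ss}$ to $DF$.
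\end{proof}

In particular, $\Lambda_f$ is partially hyperbolic with a one-dimensional center. The projection is a bijection between ergodic measures on $\Lambda_f$ and on $K$ that preserves entropy and the center exponent. Such a measure is nonhyperbolic exactly when its center exponent is zero.

\subsection{The main results}
\begin{thm}\label{thm:diffeo}
Let $F_0$ be as in Proposition~\ref{prop:large} (in either variant) or as in Proposition~\ref{prop:isometric}, and let $f_0$ be given by \eqref{eq:lift} with $\rho$ small. For every $f$ in a $C^3$-neighbourhood of $f_0$, exactly one measure $\mu_f$ has the largest entropy among the nonhyperbolic ergodic measures on $\Lambda_f$. Furthermore:
\begin{enumerate}[(i)]
\item the support of $\mu_f$ is $\Lambda_f$;
\item $\mu_f$ mixes H\"older observables exponentially;
\item $(f,\mu_f)$ is isomorphic to a Bernoulli shift of entropy $\min_{-1\le s\le0}P(s)>0$;
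\item $\mu_f$ and its entropy depend continuously on $f$;
\item unless all center exponents on $\Lambda_f$ vanish, the entropy spectrum is described by items (i)--(iv) of Theorem~\ref{thm:spectrum}. The exception does not occur in the setting of Proposition~\ref{prop:large}.
\end{enumerate}
\end{thm}
\begin{proof}
The quotient $F$ from Lemma~\ref{lem:quotient} is exact and transversal by Section~\ref{sec:open}. Let $\mu_f$ be the lift of $\mu_F$. Existence, uniqueness, and (v) follow from Theorem~\ref{thm:spectrum}. Item (i) follows from Theorem~\ref{thm:gap}. Item (iii) follows from Theorem~\ref{thm:Bernoulli} and the bound $P(s)\ge\log(N/b)$. Item (iv) follows from Lemma~\ref{lem:continuity}, because an invariant measure on $K$ has only one invariant lift.

For (ii), extend a H\"older observable $\phi$ to $\T^2\times B$ and put $\phi_k(x)=\phi(f^k(x,0))$. Then $\phi\circ f^k-\phi_k\circ\pi$ is exponentially small in $k$, and the H\"older norm of $\phi_k$ grows at most exponentially. To estimate a correlation at time $n$, replace both observables in this way, with $k$ a small multiple of $n$, and apply \eqref{eq:decay}.
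\end{proof}

\begin{thm}\label{thm:manifold}
Let $M$ be a closed manifold of dimension $d\ge3$. There are an open set $V\subset M$ and a nonempty $C^3$-open set $\mathcal U$ of diffeomorphisms of $M$, containing smooth ones, with the following properties. For every $f\in\mathcal U$, the maximal invariant set $\Lambda_f$ in $V$ is compact, transitive, and partially hyperbolic with a one-dimensional center. It carries hyperbolic ergodic measures with center exponents of both signs. Among its nonhyperbolic ergodic measures exactly one has the largest entropy. This measure is fully supported, exponentially mixing, and Bernoulli, and it depends continuously on $f$.
\end{thm}
\begin{proof}
Take the horseshoe variant of Proposition~\ref{prop:large}. By Theorem~\ref{thm:diffeo} it suffices to realise $f_0$, near $\overline V$, as a restriction of a diffeomorphism of $M$. In the coordinates $(u,z)\in\R^{d-1}$, the map $f_0$ sends finitely many disjoint boxes affinely to disjoint boxes, preserving orientation. Since $d-1\ge2$, this map extends to a compactly supported diffeomorphism of $\R^{d-1}$. The circle maps $y\mapsto g(y)+\tau(u)$ can be deformed smoothly to the identity as $(u,z)$ leaves a neighbourhood of the boxes. We obtain a compactly supported diffeomorphism of $\R^{d-1}\times\T$. This manifold embeds as an open subset of $M$, and we extend by the identity.
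\end{proof}

We finish with a consequence for linear cocycles. Let $R_\theta$ denote the rotation of the plane by the angle $\theta$.

\begin{cor}\label{cor:cocycle}
Let $\lambda>1$, let $\tau$ be as in Proposition~\ref{prop:large}, and let $D$ be large. Consider any $SL(2,\R)$-cocycle over $u\mapsto Du$ that is sufficiently $C^2$-close to $u\mapsto R_{\pi\tau(u)}\operatorname{diag}(\lambda,\lambda^{-1})$. Among the ergodic measures of $u\mapsto Du$ for which its Lyapunov exponent is zero, exactly one has the largest entropy. This measure is fully supported and exponentially mixing, and its natural extension is Bernoulli.
\end{cor}
\begin{proof}
The action on the projective line is a model map $F$ in the solenoid variant, and Proposition~\ref{prop:large} applies to it. Every ergodic measure on the base has an ergodic lift. The lift has the same entropy, because the fibre maps are circle homeomorphisms. By Oseledets' theorem, its center exponent is $\pm2$ times the Lyapunov exponent of the cocycle. So the projection of $\mu_F$ is the only maximiser, and it inherits the stated properties as a factor of $\mu_F$.
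\end{proof}

\begin{thebibliography}{99}

\bibitem{AGT} A.~Avila, S.~Gou\"ezel, and M.~Tsujii. Smoothness of solenoidal attractors. \emph{Discrete Contin. Dyn. Syst.}, 15:21--35, 2006.

\bibitem{BBD} J.~Bochi, C.~Bonatti, and L.~J. D\'{\i}az. Robust criterion for the existence of nonhyperbolic ergodic measures. \emph{Comm. Math. Phys.}, 344:751--795, 2016.

\bibitem{BDK} C.~Bonatti, L.~J. D\'{\i}az, and D.~Kwietniak. Robust existence of nonhyperbolic ergodic measures with positive entropy and full support. \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci. (5)}, 22:1643--1672, 2021.

\bibitem{BE} O.~Butterley and P.~Eslami. Exponential mixing for skew products with discontinuities. \emph{Trans. Amer. Math. Soc.}, 369:783--803, 2017.

\bibitem{CL} R.~Castorrini and C.~Liverani. Quantitative statistical properties of two-dimensional partially hyperbolic systems. \emph{Adv. Math.}, 409, 2022.

\bibitem{DGR1} L.~J. D\'{\i}az, K.~Gelfert, and M.~Rams. Entropy spectrum of Lyapunov exponents for nonhyperbolic step skew-products and elliptic cocycles. \emph{Comm. Math. Phys.}, 367:351--416, 2019.

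\bibitem{DGR2} L.~J. D\'{\i}az, K.~Gelfert, and M.~Rams. Variational principle for nonhyperbolic ergodic measures: skew products and elliptic cocycles. \emph{Comm. Math. Phys.}, 394:73--141, 2022.

\bibitem{DGR3} L.~J. D\'{\i}az, K.~Gelfert, and M.~Rams. Loosely Bernoulli zero exponent measures for elliptic matrix cocycles. Preprint.

\bibitem{DGRZ} L.~J. D\'{\i}az, K.~Gelfert, M.~Rams, and J.~Zhang. Full flexibility of entropies among ergodic measures for partially hyperbolic diffeomorphisms. arXiv:2505.03079, 2025.

\bibitem{DKR} D.~Dolgopyat, A.~Kanigowski, and F.~Rodriguez Hertz. Exponential mixing implies Bernoulli. \emph{Ann. of Math. (2)}, 199:1225--1292, 2024.

\bibitem{Faure} F.~Faure. Semiclassical origin of the spectral gap for transfer operators of a partially expanding map. \emph{Nonlinearity}, 24:1473--1498, 2011.

\bibitem{GIKN} A.~Gorodetski, Yu.~Ilyashenko, V.~Kleptsyn, and M.~Nalsky. Nonremovable zero Lyapunov exponents. \emph{Funct. Anal. Appl.}, 39:21--30, 2005.

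\bibitem{Hennion} H.~Hennion. Sur un th\'eor\`eme spectral et son application aux noyaux lipchitziens. \emph{Proc. Amer. Math. Soc.}, 118:627--634, 1993.

\bibitem{HPS} M.~Hirsch, C.~Pugh, and M.~Shub. \emph{Invariant manifolds}. Lecture Notes in Math. 583, Springer, 1977.

\bibitem{KeLi} G.~Keller and C.~Liverani. Stability of the spectrum for transfer operators. \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4)}, 28:141--152, 1999.

\bibitem{KN} V.~Kleptsyn and M.~Nalsky. Stability of the existence of nonhyperbolic measures for $C^1$-diffeomorphisms. \emph{Funktsional. Anal. i Prilozhen.}, 41(4):30--45, 2007.

\bibitem{KL} D.~Kwietniak and M.~\L\k{a}cka. Feldman--Katok pseudometric and the GIKN construction of nonhyperbolic ergodic measures. arXiv:1702.01962.

\bibitem{Ledrappier} F.~Ledrappier. Principe variationnel et syst\`emes dynamiques symboliques. \emph{Z. Wahrscheinlichkeitstheorie Verw. Gebiete}, 30:185--202, 1974.

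\bibitem{Liu} P.-D. Liu. Ruelle inequality relating entropy, folding entropy and negative Lyapunov exponents. \emph{Comm. Math. Phys.}, 240:531--538, 2003.

\bibitem{Ornstein} D.~S. Ornstein. \emph{Ergodic theory, randomness, and dynamical systems}. Yale University Press, 1974.

\bibitem{RRTU} F.~Rodriguez Hertz, M.~A. Rodriguez Hertz, A.~Tahzibi, and R.~Ures. Maximizing measures for partially hyperbolic systems with compact center leaves. \emph{Ergodic Theory Dynam. Systems}, 32:825--839, 2012.

\bibitem{Ruelle} D.~Ruelle. Positivity of entropy production in nonequilibrium statistical mechanics. \emph{J. Statist. Phys.}, 85:1--23, 1996.

\bibitem{TY} A.~Tahzibi and J.~Yang. Invariance principle and rigidity of high entropy measures. \emph{Trans. Amer. Math. Soc.}, 371:1231--1251, 2019.

\bibitem{Tsujii1} M.~Tsujii. Fat solenoidal attractors. \emph{Nonlinearity}, 14:1011--1027, 2001.

\bibitem{Tsujii2} M.~Tsujii. Decay of correlations in suspension semi-flows of angle-multiplying maps. \emph{Ergodic Theory Dynam. Systems}, 28:291--317, 2008.

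\bibitem{Walters} P.~Walters. \emph{An introduction to ergodic theory}. Springer, 1982.

\bibitem{Zhang} Z.~Zhang. On the smooth dependence of SRB measures for partially hyperbolic systems. \emph{Comm. Math. Phys.}, 358:45--79, 2018.

\end{thebibliography}

\end{document}
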